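\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\SA}{\mathbb S}
\newcommand{\G}{\mathcal G}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title[Grushin equations with critical potentials]{Asymptotics and unique continuation for Grushin equations with critical potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Delta_\alpha=\Delta_x+|x|^{2\alpha}\Delta_y$ on $\R^h\times\R^k$, with $\alpha>0$, and let $Q=h+(\alpha+1)k$. We show that nontrivial solutions of $-\Delta_\alpha u=Vu$ have a nonzero homogeneous blow-up profile at degenerate points whenever $V\in L^\sigma_\loc$ with $\sigma>Q/2$. For rational $\alpha$ we prove strong unique continuation at the endpoint $V\in L^{Q/2}_\loc$, and also for Hardy potentials. The exponents are optimal. The arithmetic condition cannot be dropped: if $h,k\ge2$ and $h+k\ge12$, the endpoint result fails, with a complex potential, for almost every $\alpha$.
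\end{abstract}

\maketitle

\section{Introduction}

Let $h,k\ge1$, $N=h+k$, let $\alpha>0$ be real, and put $\beta=\alpha+1$. The Baouendi--Grushin operator
\[
\Delta_\alpha=\Delta_x+|x|^{2\alpha}\Delta_y,\qquad (x,y)\in\R^h\times\R^k,
\]
is elliptic except on $\Sigma=\{x=0\}$. It has degree two with respect to the dilations $\delta_r(x,y)=(rx,r^\beta y)$. The associated homogeneous dimension, gauge and angular function are
\[
Q=h+\beta k,\qquad \rho=(|x|^{2\beta}+\beta^2|y|^2)^{\frac1{2\beta}},\qquad \psi=\frac{|x|^{2\alpha}}{\rho^{2\alpha}} .
\]
We write $B_r=\{\rho<r\}$, $\SA=\partial B_1$ and $\N=\{0,1,2,\dots\}$.

We study weak solutions of
\begin{equation}\label{eq:u}
-\Delta_\alpha u=Vu\qquad\text{in }\Omega,
\end{equation}
where $\Omega\subset\R^N$ is open and connected, and $u$ and $V$ may be complex valued. Translations in $y$ preserve $\Delta_\alpha$, so we take the degenerate point under study to be $0\in\Omega$.

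\subsection{Asymptotic behavior at a degenerate point}

Abatangelo, Ferrero and Luzzini \cite[Theorem 1.1]{AFL} identified the blow-up profile of solutions at the origin when $\alpha$ is an integer and $V\in W^{1,\sigma}_\loc(\Omega)$ with $\sigma>Q/2$. They use an Almgren monotonicity formula, and the Pohozaev identity behind it involves $\nabla V$. We obtain their conclusion with no assumption on $\nabla V$, and for every $\alpha>0$.

Let $\mathcal P$ be the span of the functions $Y(x)|x|^{2\beta j}y^J$, where $Y$ is a homogeneous harmonic polynomial on $\R^h$, $j\in\N$ and $J\in\N^k$. Let $\mathcal H_n$ be the space of those $P\in\mathcal P$ with $\Delta_\alpha P=0$ and $P\circ\delta_r=r^nP$. The possible degrees $n$ lie in
\[
\Lambda=\N+\beta\N\quad\text{if }h\ge2,\qquad \Lambda=\{0,1\}+\beta\N\quad\text{if }h=1 .
\]

\begin{theorem}\label{t:main}
Let $\alpha>0$, and let $V\in L^{Q/2}_\loc(\Omega)$ satisfy, for some $i_0$,
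\begin{equation}\label{eq:dini}
\sum_{i\ge i_0}\|V\|_{L^{Q/2}(B_{e^{-i}}\setminus B_{e^{-i-1}})}<\infty .
\end{equation}
If $u$ is a nontrivial weak solution of \eqref{eq:u}, there are $\ell\in\Lambda$ and $P\in\mathcal H_\ell\setminus\{0\}$ such that, for every $R>0$,
\[
r^{-\ell}\,u\circ\delta_r\to P\qquad\text{in }W^{1,2}_\alpha(B_R)\text{ as }r\to0^+ .
\]
Condition \eqref{eq:dini} holds if $V\in L^\sigma_\loc(\Omega)$ for some $\sigma>Q/2$. In that case the convergence is also uniform in $B_R$, and the error is $O(r^\varepsilon)$ in both norms for some $\varepsilon>0$.
\end{theorem}

In the notation of \cite{AFL}, $P|_\SA$ is an eigenfunction of the polar operator $-\mathcal L_\Theta$ with eigenvalue $\ell(\ell+Q-2)/\beta^2$.

We say that $u$ \emph{vanishes to infinite order} at $z_0$ if $\int_{|z-z_0|<r}|u|^2=O(r^n)$ for every $n$. Without \eqref{eq:dini}, the profile survives up to a slowly varying coefficient. Below, $\|\cdot\|$ is any norm on the finite-dimensional space $\mathcal H_\ell$.

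\begin{theorem}\label{t:blow}
Let $\alpha>0$ and $V\in L^{Q/2}_\loc(\Omega)$. Let $u$ be a weak solution of \eqref{eq:u} that does not vanish to infinite order at $0$. Then there are $\ell\in\Lambda$ and $P_r\in\mathcal H_\ell\setminus\{0\}$ such that, as $r\to0^+$,
\[
\log\|P_r\|=o(\log r),\qquad \|r^{-\ell}u\circ\delta_r-P_r\|_{W^{1,2}_\alpha(B_R)}=o(\|P_r\|)\quad\text{for every }R>0 .
\]
\end{theorem}

\begin{remark}
Theorem \ref{t:main} is false if one assumes only $V\in L^{Q/2}_\loc$. The function $u=\log(1/\rho)$ solves \eqref{eq:u} in $B_{1/2}$ with $V=(Q-2)\psi\rho^{-2}/\log(1/\rho)\in L^{Q/2}$. The terms in \eqref{eq:dini} are then comparable to $1/i$. So summability cannot be replaced by $p$-summability for any $p>1$.
\end{remark}

\subsection{Unique continuation at the critical exponent}

For the Laplacian in dimension $N\ge3$, Jerison and Kenig \cite{JK} proved strong unique continuation for $V\in L^{N/2}_\loc$, and Pan \cite{Pa} proved it for inverse square potentials. The next theorem gives both results for $\Delta_\alpha$. In particular it covers every positive integer $\alpha$ and all $h,k\ge1$.

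\begin{theorem}\label{t:sucp}
Suppose that $\alpha$ is rational or that $h=1$. Let $V=V_1+V_2$, where $V_1\in L^{Q/2}_\loc(\Omega)$ and $\rho^2V_2$ is bounded. If a weak solution of \eqref{eq:u} vanishes to infinite order at $0$, then it vanishes in $\Omega$.
\end{theorem}

Both exponents are optimal. Indeed, $u=\exp(-\log^2\rho)$ solves \eqref{eq:u} in $B_{1/2}$ with $|V|\le C\rho^{-2}\log^2\rho$, and this potential lies in $L^\sigma$ for every $\sigma<Q/2$.

\begin{corollary}\label{c:uc}
Let $\alpha>0$, let $V\in L^{Q/2}_\loc(\Omega)$, and let $u$ be a weak solution of \eqref{eq:u}. Then $u\equiv0$ in each of the following cases:
\begin{itemize}
\item[(i)] $u$ vanishes on a set of positive measure;
\item[(ii)] $u$ vanishes to infinite order at a point of $\Omega$, and either $\alpha$ is rational, or $h=1$, or $V\in L^\sigma_\loc(\Omega)$ for some $\sigma>Q/2$.
\end{itemize}
\end{corollary}

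One might expect the arithmetic hypothesis in Theorem \ref{t:sucp} to be unnecessary. It is not.

\begin{theorem}\label{t:counter}
Let $h,k\ge2$. In each of the following cases, \eqref{eq:u} has a nontrivial complex-valued weak solution in $\R^N$ that vanishes to infinite order at $0$.
\begin{itemize}
\item[(i)] For $N\ge12$ and almost every $\alpha>0$, including every algebraic irrational $\alpha$, with a suitable $V\in L^{Q/2}(\R^N)$.
\item[(ii)] For every badly approximable $\alpha>0$, such as $\sqrt2$, with a suitable $V$ satisfying $|V|\le C\psi\rho^{-2}$.
\end{itemize}
\end{theorem}

We do not settle the endpoint $L^{Q/2}$ for the remaining irrational $\alpha$ and dimensions with $h\ge2$. Nor do we know whether there are real-valued counterexamples.

The study of strong unique continuation for $\Delta_\alpha$ began with Garofalo \cite{G}, whose potentials are controlled pointwise by a multiple of $\psi$. Garofalo and Shen \cite{GS} treated $V\in L^\sigma_\loc$ for $\alpha=k=1$ and $h\ge2$. De Bie and Lian \cite{DL} extended this to integer $\alpha$ and general $k$. They require, for instance, $\sigma>h$ when $\alpha=k=1$, and $\sigma>\beta(N-2)+1$ when $h\ge4$ and $k\ge2$. These works reach the full range $\sigma>Q/2$ only for $(h,k,\alpha)=(2,1,1)$, and they never reach the endpoint. For the example $(h,k,\alpha)=(7,2,1)$ discussed in \cite{AFL}, one needs $V\in L^\sigma_\loc$ with $\sigma>15$ in \cite{DL}, and $V\in W^{1,\sigma}_\loc$ with $\sigma>11/2$ in \cite{AFL}. Theorem \ref{t:sucp} needs only $V\in L^{11/2}_\loc$.

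Recently Banerjee and Garofalo \cite{BG} treated $|V|\le C\rho^{-2+\varepsilon}$ for $h\ge3$ and $0<\alpha\le1$. They also allow variable coefficients, which we do not consider. Their potentials lie in $L^\sigma_\loc$ for some $\sigma>Q/2$, so Corollary \ref{c:uc} removes both restrictions in the case of $\Delta_\alpha$. Hardy-type potentials were treated for $\alpha=k=1$ by Banerjee and Mallick \cite{BMal}, and the general case is stated as open in \cite{BMan}. Theorems \ref{t:sucp} and \ref{t:counter} show that the answer depends on $\alpha$.

Our main tool is the scale-invariant Carleman inequality
\begin{equation}\label{eq:JK}
\|\rho^{-\tau}u\|_{L^{\frac{2Q}{Q-2}}}\le C\,\|\rho^{-\tau}\Delta_\alpha u\|_{L^{\frac{2Q}{Q+2}}},\qquad u\in C^\infty_c(\R^N\setminus\{0\}).
\end{equation}
It holds uniformly for $\tau\ge0$ at a fixed positive distance from $\frac{Q-2}2+\Lambda$. As in Jerison \cite{J} and in \cite{GS,DL}, we derive it from bounds for spectral projections on the sphere. We obtain these bounds from an endpoint Strichartz estimate for a harmonic oscillator attached to $\Delta_\alpha$. Hermite projections and Strichartz estimates were used in this spirit for parabolic Carleman inequalities, see \cite{EV,KT2}. The oscillator lives on the product of $\R^k$ with a cone, and Lemma \ref{l:kernel} is a variant of the dispersive bounds on cones of Jia and Zhang \cite{JZ} and Taira \cite{Ta}. The counterexamples follow the idea, used for instance by Meshkov \cite{Me}, of passing successively from one harmonic to the next.

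Section \ref{s:setting} fixes the functional setting and Section \ref{s:spherical} introduces spherical coordinates. Section \ref{s:carleman} contains the Carleman estimate and the proofs of the positive results. It relies on a spectral estimate whose proof is postponed to Section \ref{s:strichartz}. Theorem \ref{t:counter} is proved in Section \ref{s:counter}, and the Appendix contains a bound for a Bessel series.

\section{Functional setting}\label{s:setting}

Note that $Q>N\ge2$. Throughout,
\[
q=\frac{2Q}{Q-2},\qquad q'=\frac{2Q}{Q+2},\qquad\text{so that}\quad \frac1{q'}-\frac1q=1-\frac2q=\frac2Q .
\]
Constants depend only on $h,k,\alpha$ unless we say otherwise.

Put $\nabla_\alpha u=(\nabla_xu,\nabla_y(|x|^\alpha u))$, in the sense of distributions. The space $W^{1,2}_\alpha(\Omega)$ consists of the $u\in L^2(\Omega)$ with $\nabla_\alpha u\in L^2(\Omega)$. Mollifying first in $y$ and then in $x$ shows that its compactly supported elements are limits of $C_c^\infty$ functions. They satisfy the Sobolev inequality (see \cite{FGW,Mo})
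\begin{equation}\label{eq:sob}
\|u\|_{L^q}\le C\|\nabla_\alpha u\|_{L^2}.
\end{equation}
A \emph{weak solution} of \eqref{eq:u} is a function $u\in W^{1,2}_{\alpha,\loc}(\Omega)$ with $Vu\in L^1_\loc(\Omega)$ and
\[
\int\nabla_\alpha u\cdot\nabla_\alpha\phi=\int Vu\phi\qquad\text{for all }\phi\in C_c^\infty(\Omega).
\]

We use two standard consequences of \eqref{eq:sob}. Let $-\Delta_\alpha w=Vw+f$, and let $\eta$ be a Lipschitz cutoff on whose support $V$ has small $L^{Q/2}$ norm. Testing with $\eta^2\bar w$ gives
\begin{equation}\label{eq:cacc}
\|\eta w\|_{L^q}+\|\nabla_\alpha(\eta w)\|_{L^2}\le C\big(\|w\nabla_\alpha\eta\|_{L^2}+\|\eta f\|_{L^{q'}}\big).
\end{equation}
If $\sigma>Q/2$ and $\|V\|_{L^\sigma(B_{2R})}\le1$, Moser's iteration applied to the subsolution $|w|$ gives
\begin{equation}\label{eq:moser}
\|w\|_{L^\infty(B_R)}\le C_{R,\sigma}\big(\|w\|_{L^2(B_{2R})}+\|f\|_{L^\sigma(B_{2R})}\big).
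\end{equation}

Outside $\Sigma$ the operator is elliptic with smooth coefficients, and $Q/2>N/2$. So the following is classical \cite{JK,So,KT1,dFG}. (For $N=2$, the variable $|x|^\beta/\beta$ reduces the principal part to the Laplacian.)
\begin{itemize}
\item[(E)] Let $V\in L^{Q/2}_\loc$ on a connected open set disjoint from $\Sigma$. A weak solution there that vanishes to infinite order at a point, or on a set of positive measure, vanishes identically.
\end{itemize}

\section{Spherical coordinates and Grushin harmonics}\label{s:spherical}

Write points as $\delta_\rho\Theta$ with $\Theta\in\SA$, and define the measure $d\Theta$ by $dx\,dy=\rho^{Q-1}d\rho\,d\Theta$. Then (see \cite{G,AFL})
\begin{equation}\label{eq:polar}
\Delta_\alpha=\psi\Big(\partial_\rho^2+\frac{Q-1}\rho\,\partial_\rho+\frac{\beta^2}{\rho^2}\mathcal L_\Theta\Big),
\end{equation}
where $\mathcal L_\Theta$ is elliptic with smooth coefficients on $\SA\setminus\Sigma$. The spaces $L^p(\SA)$ refer to $d\Theta$, while $L^2_\psi=L^2(\SA,\psi\,d\Theta)$ has norm $\|\cdot\|$.

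For integer $\alpha$, the next lemma is proved in \cite{GS,DL} when $h\ge2$ and by Bramati and Luzzini \cite{BrL} when $h=1$. We include the short proof for real $\alpha$.

\begin{lemma}
$L^2_\psi$ is the orthogonal sum of the spaces $\mathcal H_n|_\SA$, $n\in\Lambda$.
\end{lemma}

\begin{proof}
Orthogonality follows from Green's formula on $B_1$. Let $\mathcal P_n$ be the part of $\mathcal P$ of degree $n$. The operator $\mathcal D=|x|^{-2\alpha}\Delta_\alpha$ maps $\mathcal P_n$ into $\mathcal P_{n-2\beta}$, and $\rho^{2\beta}\mathcal P\subset\mathcal P$. For $P\in\mathcal H_n$, formula \eqref{eq:polar} gives
\[
\mathcal D(\rho^{2\beta j}P)=2\beta j\,(2\beta j+2n+Q-2)\,\rho^{2\beta(j-1)}P .
\]
By induction on the degree, $\mathcal D$ maps $\rho^{2\beta}\mathcal P_{n-2\beta}$ onto $\mathcal P_{n-2\beta}$, and $\mathcal P_n=\sum_j\rho^{2\beta j}\mathcal H_{n-2\beta j}$. It remains to see that $\mathcal P|_\SA$ is dense. Parametrize $\SA\setminus\Sigma$ by $x/|x|$ and $y$, expand in spherical harmonics of $x/|x|$, and apply the Weierstrass theorem in $y$.
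\end{proof}

Let $A$ be the self-adjoint operator on $L^2_\psi$ that equals $n+\frac{Q-2}2$ on $\mathcal H_n|_\SA$. Thus $A^2=-\beta^2\mathcal L_\Theta+\frac{(Q-2)^2}4$. Fix an orthonormal basis $\{\Psi_j\}$ with $A\Psi_j=\lambda_j\Psi_j$, and note that $\lambda_j\ge\frac{Q-2}2>0$.

We pass to the cylinder $\R\times\SA$ by putting
\[
\rho=e^{-t},\qquad v=\rho^{\frac{Q-2}2}u,\qquad F=-\rho^{\frac{Q+2}2}\Delta_\alpha u,\qquad W=\rho^2V .
\]
These substitutions preserve the $L^q$ norm of $u$, the $L^{q'}$ norm of $\Delta_\alpha u$ and the $L^{Q/2}$ norm of $V$. We write $\|\cdot\|_{p,i}$ for the norm of $L^p((i,i+1)\times\SA)$. Set
\[
v_j(t)=\int_\SA v\,\overline{\Psi_j}\,\psi\,d\Theta,\qquad F_j(t)=\int_\SA F\,\overline{\Psi_j}\,d\Theta .
\]
Test the equation with $\rho^{-(Q-2)/2}\phi(t)\overline{\Psi_j}$, which is of class $C^2_c$ when $\phi\in C_c^\infty(\R)$. This gives $-v_j''+\lambda_j^2v_j=F_j$. Hence, if $v\in L^q$ and $F\in L^{q'}$,
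\begin{equation}\label{eq:green}
v_j(t)=\frac1{2\lambda_j}\int_\R e^{-\lambda_j|t-t'|}F_j(t')\,dt' .
\end{equation}
We then write $v=\G F$. By \eqref{eq:sob} and the Lax--Milgram theorem, $\G F$ exists for every $F\in L^{q'}$, and the corresponding $u$ has finite energy. When the integral converges absolutely we put
\[
c_j(F)=\frac1{2\lambda_j}\int_\R e^{\lambda_jt}F_j(t)\,dt=\lim_{t\to+\infty}e^{\lambda_jt}v_j(t).
\]

\section{The Carleman estimate}\label{s:carleman}

The following estimate is proved in Section \ref{s:strichartz}.

\begin{proposition}\label{p:window}
Let $\tau\ge0$ and $L\ge1$. If $w$ lies in the span of the $\Psi_j$ with $|\lambda_j-\tau|\le L$, then
\[
\|w\|_{L^q(\SA)}^2\le C\big((\tau+L)L\big)^{1-\frac1Q}\|w\|^2 .
\]
\end{proposition}

For $\tau\ge0$, let $\Pi_\tau$ be the orthogonal projection onto $\ker(A-\tau)$, which may be trivial. Let
\[
g(\tau)=\min\big\{1,\ \operatorname{dist}(\tau,\operatorname{spec}A\setminus\{\tau\})\big\}>0 .
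\]

\begin{proposition}\label{p:carleman}
Let $\tau\ge0$. Let $F\in L^{q'}$ be supported in $\{t\ge0\}$, with $\|F\|_{q',i}=O(e^{-\tau'i})$ for all $\tau'<\tau$. Put $v=\G F$ and
\[
\mathcal R_\tau=e^{\tau t}\Big(v-\Pi_\tau v-\sum_{\lambda_j<\tau}c_j(F)e^{-\lambda_jt}\Psi_j\Big).
\]
Then, with $C$ independent of $\tau$,
\begin{equation}\label{eq:C1}
\|\mathcal R_\tau\|_{q,i}\le C\sum_{i'}e^{-g(\tau)|i-i'|/2}\|e^{\tau t}F\|_{q',i'} .
\end{equation}
Moreover, if $g(\tau)\ge g_0>0$ and $F=F'+F''$, then
\begin{equation}\label{eq:C2}
\|\mathcal R_\tau\|_{L^q}\le C_{g_0}\Big(\|e^{\tau t}F'\|_{L^{q'}}+(1+\tau)^{-\frac1Q}\|e^{\tau t}F''\|_{L^q}\Big).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:green}, the $j$-th coefficient of $\mathcal R_\tau$ is the convolution of $e^{\tau t}F_j$ with $m(\cdot,\lambda_j)$, where $m(t,\tau)=0$ and
\[
m(t,\lambda)=\frac{e^{\tau t-\lambda|t|}}{2\lambda}\quad(\lambda>\tau),\qquad
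m(t,\lambda)=\mathbf 1_{t<0}\,e^{\tau t}\,\frac{\sinh\lambda t}\lambda\quad(\lambda<\tau).
\]
Since $\lambda^{-1}\sinh\lambda|t|\le e^{\lambda|t|}\min\{|t|,\frac1{2\lambda}\}$, in all cases
\[
|m(t,\lambda)|\le\frac2{\tau+\lambda}\,e^{-|\lambda-\tau||t|/2}.
\]
Let $\varkappa(t)$ be the norm of $f\mapsto\sum_jm(t,\lambda_j)\big(\int f\overline{\Psi_j}\,d\Theta\big)\Psi_j$ from $L^{q'}(\SA)$ to $L^q(\SA)$. Split the spectrum into the set $|\lambda-\tau|\le1$ and the sets $L/2<|\lambda-\tau|\le L$, for $L=2,4,8,\dots$. On each of them $\tau+\lambda\ge c(\tau+L)$, with $L=1$ for the first. Proposition \ref{p:window} and its dual give
\[
\varkappa(t)\le C(1+\tau)^{-\frac1Q}e^{-g(\tau)|t|/2}+C\sum_{L}(\tau+L)^{-\frac1Q}L^{1-\frac1Q}e^{-L|t|/4}.
\]
Therefore
\[
\varkappa(t)\le C\min\big\{|t|^{-1+\frac2Q},\,(1+\tau)^{-\frac1Q}|t|^{-1+\frac1Q}\big\}\quad\text{for }|t|\le1,
\]
and $\varkappa(t)\le C(1+\tau)^{-\frac1Q}e^{-g(\tau)|t|/2}$ for $|t|\ge1$. Now
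\[
\|\mathcal R_\tau(t)\|_{L^q(\SA)}\le\int\varkappa(t-t')\,\|e^{\tau t'}F(t')\|_{L^{q'}(\SA)}\,dt' .
\]
By the Hardy--Littlewood--Sobolev inequality, convolution with $|t|^{-1+2/Q}$ maps $L^{q'}(\R)$ to $L^q(\R)$. This gives \eqref{eq:C1} and the bound for $F'$ in \eqref{eq:C2}. For $F''$, use $\|\varkappa\|_{L^1}\le C_{g_0}(1+\tau)^{-1/Q}$ and the inclusion $L^q(\SA)\subset L^{q'}(\SA)$.
\end{proof}

If $u\in C_c^\infty(B_1\setminus\{0\})$, all $c_j(F)$ vanish. So \eqref{eq:C2} and a dilation give \eqref{eq:JK}.

In the rest of this section $u$ is a weak solution of \eqref{eq:u}. After a dilation by $e^{-i_0}$, with $i_0$ as large as we wish, we may assume $\overline{B_1}\subset\Omega$. Let $\eta(t)$ be smooth, with $\eta=0$ for $t\le0$ and $\eta=1$ for $t\ge1$. From now on $v$ corresponds to $\eta u$, so that
\begin{equation}\label{eq:cut}
F=Wv+F^0,\qquad F^0\in L^{q'},\qquad \operatorname{supp}F^0\subset[0,1]\times\SA .
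\end{equation}
We put $\omega_i=\|W\|_{Q/2,i}$ for $i\ge0$. By H\"older's inequality,
\[
\|e^{\tau t}Wv\|_{q',i}\le\omega_i\|e^{\tau t}v\|_{q,i}.
\]

\subsection{Zeros of infinite order}

\begin{lemma}\label{l:local}
Let $\alpha$ and $V$ be as in Theorem \ref{t:main} or as in Theorem \ref{t:sucp}. If $u$ vanishes to infinite order at $0$, then $u=0$ near $0$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:cacc} on annuli, treating $V_2u$ as the term $f$. This shows that $\|v\|_{q,i}$ decays faster than any exponential, and hence so does $\|F\|_{q',i}$. Thus all $c_j(F)$ vanish, and $\mathcal R_\tau=e^{\tau t}v$ for every $\tau\notin\operatorname{spec}A$.

Under \eqref{eq:dini} we may assume that $\sum\omega_i$ is small. Then \eqref{eq:C1} gives
\[
\sup_i\|e^{\tau t}v\|_{q,i}\le C\Big(\sum_i\omega_i\Big)\sup_i\|e^{\tau t}v\|_{q,i}+Ce^\tau\|F^0\|_{L^{q'}} .
\]
We absorb the first term and let $\tau\to\infty$, to find $v=0$ for $t>1$.

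If $\alpha$ is rational, $\Lambda$ is contained in an arithmetic progression. If $h=1$, it is the union of two. In both cases there are $g_0>0$ and arbitrarily large $\tau\notin\operatorname{spec}A$ with $g(\tau)\ge g_0$. Write $W=W_1+W_2$ according to $V=V_1+V_2$. We may assume that $W_1$ is small in $L^{Q/2}(\{t>0\})$. By \eqref{eq:C2},
\[
\|e^{\tau t}v\|_{L^q}\le C_{g_0}\big(\|W_1\|_{L^{Q/2}}+\tau^{-\frac1Q}\|W_2\|_{L^\infty}\big)\|e^{\tau t}v\|_{L^q}+C_{g_0}e^\tau\|F^0\|_{L^{q'}},
\]
and we conclude in the same way.
\end{proof}

\subsection{Proof of Theorem \ref{t:blow}}\label{s:blow}

Here $\omega_i\to0$, and constants may depend on $u$. By assumption,
\[
\tau=\sup\{\tau'\ge0:\ \|v\|_{q,i}=O(e^{-\tau'i})\}
\]
is finite. Proposition \ref{p:carleman} applies with this $\tau$, and $c_j(F)=0$ whenever $\lambda_j<\tau$. Put
\[
z(t)=e^{\tau t}\Pi_\tau v(t),\qquad b_i=\|e^{\tau t}v\|_{q,i},\qquad \gamma=\tfrac14\min\{g(\tau),Q-2\}.
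\]
Then $\mathcal R_\tau=e^{\tau t}v-z$, and \eqref{eq:green} gives
\[
z'(t)=\int_t^\infty e^{-2\tau(t'-t)}e^{\tau t'}\sum_{\lambda_j=\tau}F_j(t')\Psi_j\,dt' .
\]
Together with \eqref{eq:C1} and \eqref{eq:cut}, this yields
\[
E_i:=\|e^{\tau t}v-z\|_{q,i}+\sup_{[i,i+1]}\|z'\|\le Ce^{-2\gamma i}+C\sum_{i'\ge0}e^{-2\gamma|i-i'|}\omega_{i'}b_{i'} .
\]

Let $M_i=\sup_{i'\ge0}e^{-\gamma|i-i'|}b_{i'}$. By the definition of $\tau$, the numbers $M_i$ are finite and positive, and $e^{\gamma i}M_i\to\infty$. Also $M_{i'}\le e^{\gamma|i-i'|}M_i$. Hence
\[
E_i\le C\varepsilon_iM_i,\qquad\text{where}\quad \varepsilon_i=e^{-\gamma i}+\sum_{i'\ge0}e^{-\gamma|i-i'|}\omega_{i'}\to0 .
\]
Put $\bar\varepsilon_i=\sup_{i'\ge i}\varepsilon_{i'}$. Let $i,i'\ge i_1$ and $t_0\in[i,i+1]$. Summing $E_{i''}$ over the indices from $i$ to $i'$, we get
\begin{equation}\label{eq:drift}
\|e^{\tau t}v-z(t_0)\|_{q,i'}\le C\,\bar\varepsilon_{i_1}e^{\gamma|i-i'|}M_i .
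\end{equation}
Fix $i_1$ so large that $C\bar\varepsilon_{i_1}\le\frac14$. Then
\[
e^{-\gamma|i-i'|}b_{i'}\le C\|z(t_0)\|+\tfrac14M_i\qquad\text{for }i'\ge i_1 .
\]
The indices $i'<i_1$ contribute only $O(e^{-\gamma i})=o(M_i)$ to $M_i$. Therefore, for large $i$ and $t_0\in[i,i+1]$,
\begin{equation}\label{eq:z}
M_i\le C\|z(t_0)\|,\qquad \|z'(t_0)\|\le C\varepsilon_i\|z(t_0)\| .
\end{equation}
In particular $z(t_0)\ne0$, so $\tau=\ell+\frac{Q-2}2$ for some $\ell\in\Lambda$. Moreover $\log\|z(t)\|=o(t)$.

For $r=e^{-t_0}$, let $P_r\in\mathcal H_\ell$ be the harmonic with $P_r|_\SA=z(t_0)$, and let $w_r=r^{-\ell}u\circ\delta_r-P_r$. On the cylinder, and for small $r$, the restriction of $w_r$ to $B_{2R}$ becomes
\[
e^{-\tau t}\big(e^{\tau(t+t_0)}v(t+t_0)-z(t_0)\big).
\]
Since $\gamma<\tau$, we may sum \eqref{eq:drift} over $i'\ge i-i_R$, for a suitable $i_R$ depending on $R$. With \eqref{eq:z} this gives
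\begin{equation}\label{eq:wr}
\|w_r\|_{L^q(B_{2R})}\le C_R\,\bar\varepsilon_{i-i_R}\|P_r\| .
\end{equation}
Finally, $-\Delta_\alpha w_r=V_rw_r+V_rP_r$ with $V_r=r^2V\circ\delta_r$, and $\|V_r\|_{L^{Q/2}(B_{2R})}\to0$. So \eqref{eq:cacc} gives the estimate in $W^{1,2}_\alpha(B_R)$. \qed

\subsection{End of the proofs of Theorems \ref{t:main} and \ref{t:sucp}}

\begin{lemma}\label{l:weak}
Let $\alpha>0$ and $V\in L^{Q/2}_\loc(\Omega)$. If $u$ vanishes on a nonempty open set, then $u\equiv0$.
\end{lemma}

\begin{proof}
Let $O$ be the largest open set on which $u=0$, and suppose that $z_0\in\Omega\cap\partial O$. Take a small Euclidean ball $D$ centered at $z_0$. By (E), $u$ vanishes on a component of $D\setminus\Sigma$. This contradicts $z_0\notin O$, unless $h=1$ and $z_0\in\Sigma$.

In that case, translate $z_0$ to $0$. By Lemma \ref{l:local}, $u$ does not vanish to infinite order there. By Theorem \ref{t:blow}, a limit point of $P_r/\|P_r\|$ is a nonzero $P\in\mathcal H_\ell$ that vanishes on one side of $\Sigma$. But $\beta\N$ and $1+\beta\N$ are disjoint, so $P$ is either even or odd in $x$. Hence $P=0$, a contradiction.
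\end{proof}

Theorem \ref{t:sucp} follows from Lemma \ref{l:local}, and from Lemma \ref{l:weak} applied in the connected set $\Omega\setminus\{0\}$.

Under the hypotheses of Theorem \ref{t:main}, the same two lemmas show that $u$ does not vanish to infinite order at $0$. So Section \ref{s:blow} applies, and now $\sum\varepsilon_i<\infty$. By \eqref{eq:z}, $\log\|z(t)\|$ has a finite limit and $z'$ is integrable. Thus $P_r\to P\ne0$.

If $V\in L^\sigma_\loc$ with $\sigma>Q/2$, then $\omega_i=O(e^{-(2-Q/\sigma)i})$. So \eqref{eq:dini} holds and $\bar\varepsilon_i$ decays exponentially. Moreover $\|V_r\|_{L^\sigma(B_{2R})}=O(r^{2-Q/\sigma})$. The uniform convergence and the rate follow from \eqref{eq:z}, \eqref{eq:wr}, \eqref{eq:cacc} and \eqref{eq:moser}. \qed

\subsection{Proof of Corollary \ref{c:uc}}

By Lemma \ref{l:weak}, it suffices to show that $u$ vanishes on an open set. In case (i), and in case (ii) at a point outside $\Sigma$, this follows from (E). At a point of $\Sigma$ it follows from Lemma \ref{l:local}. \qed

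\section{Strichartz estimates and spectral bounds}\label{s:strichartz}

Put $s=|x|^\beta/\beta$, $\theta=x/|x|$ and $S=\rho^\beta/\beta=(s^2+|y|^2)^{1/2}$. We consider the oscillator
\[
H=-|x|^{-2\alpha}\Delta_\alpha+S^2\qquad\text{on }\mathfrak H=L^2(\R^N,|x|^{2\alpha}dx\,dy).
\]
Let $X=(0,\infty)\times S^{h-1}$, with measure $s\,ds\,d\theta$. The map $f\mapsto\tilde f=\beta^{1/2}|x|^{(h-2)/2}f$ is unitary from $\mathfrak H$ onto $L^2(X\times\R^k)$. It turns $H$ into $H_X+H_y$, where $H_y=-\Delta_y+|y|^2$. On spherical harmonics of degree $l$ (with $l\in\{0,1\}$ if $h=1$),
\[
H_X=-\partial_s^2-\frac1s\partial_s+\frac{\nu_l^2}{s^2}+s^2,\qquad \nu_l=\frac{l+(h-2)/2}\beta>-\frac12 .
\]

We use the self-adjoint realization whose eigenfunctions are the products of the Laguerre functions $s^{\nu_l}L_j^{\nu_l}(s^2)e^{-s^2/2}$ with spherical harmonics of degree $l$ and Hermite functions of $y$. In the original variables they lie in $e^{-S^2/2}\mathcal P\subset C^2(\R^N)$. Integration by parts then shows that every $f\in C_c^2(\R^N)$ with $|x|^{-2\alpha}\Delta_\alpha f\in\mathfrak H$ belongs to the domain of $H$.

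Let $Z_l(\theta,\theta')$ be the kernel of the projection onto spherical harmonics of degree $l$, and put
\[
K(M,\theta,\theta')=\sum_le^{-i\pi\nu_l/2}J_{\nu_l}(M)Z_l(\theta,\theta').
\]
By the Hille--Hardy formula \cite[(5.1.15)]{Sz}, for $0<t\le\pi/4$ the kernel of $e^{-itH_X}$ is
\begin{equation}\label{eq:mehler}
\frac{e^{\frac i2(s^2+s'^2)\cot2t}}{i\sin2t}\,K\Big(\frac{ss'}{\sin2t},\theta,\theta'\Big).
\end{equation}
Taking $t=\pi/4$, we see that the operator $\mathcal K$ with kernel $K(ss',\theta,\theta')$ is unitary on $L^2(X)$. The following bound is proved in the Appendix.

\begin{lemma}\label{l:kernel}
We have $|K|\le CM^{\nu_0}$ for $M\le2$, and $|K|\le CM^{\frac{h-2}2}\log(2+M)$ for $M\ge1$.
\end{lemma}

\begin{lemma}\label{l:disp}
Let $2<p<\infty$ and $\epsilon=1-2/p$, and suppose that
\begin{equation}\label{eq:range}
\frac{h-2}2\,\epsilon<a<\nu_0+1-\epsilon .
\end{equation}
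Then, on $X\times\R^k$ and for $0<|t|\le\pi/4$,
\[
\|s^{-a}e^{-itH}s^{-a}\|_{L^{p'}\to L^p}\le C_{a,p}\,|t|^{-a-(1+k/2)\epsilon}.
\]
\end{lemma}

\begin{proof}
We first show that $s^{-a}\mathcal Ks^{-a}$ maps $L^{p'}(X)$ to $L^p(X)$. Take a smooth partition of unity $1=\chi_0(M)+\sum_{j\ge1}\chi(2^{-j}M)$, with $\chi_0$ supported in $M\le2$ and $\chi$ supported in $[\frac12,2]$. Split the kernel accordingly, with $M=ss'$.

Consider the piece $\chi_0$. Multiply the input by $s^{2/p'}$ and the output by $s^{2/p}$. The kernel with respect to $ds'/s'$ is then bounded by $CM^{\nu_0-a+2/p}\mathbf 1_{M\le2}$. The exponent is positive by \eqref{eq:range}, so Young's inequality on the multiplicative group applies.

The $j$-th piece has norm at most $Cj\,2^{-ja}2^{j(h-2)/2}$ from $L^1$ to $L^\infty$, by Lemma \ref{l:kernel}. Next write $M^{-a}\chi(M)=\int c(\xi)M^{i\xi}d\xi$ with $c\in L^1(\R)$. Since $s^{i\xi}\mathcal Ks^{i\xi}$ is unitary, the same piece has norm at most $C2^{-ja}$ on $L^2$. By interpolation, its norm from $L^{p'}$ to $L^p$ is at most $Cj\,2^{-j(a-(h-2)\epsilon/2)}$. This is summable by \eqref{eq:range}.

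Now \eqref{eq:mehler} and scaling give the bound $C|t|^{-a-\epsilon}$ for $s^{-a}e^{-itH_X}s^{-a}$. Negative $t$ are covered by complex conjugation. Mehler's formula gives the bound $C|t|^{-k\epsilon/2}$ for $e^{-itH_y}$. Since $p'\le p$, Minkowski's inequality shows that the two bounds multiply.
\end{proof}

We use the abstract endpoint estimate of Keel and Tao \cite[Theorem 10.1]{KeT} in the following form. Let $\mathfrak H$ be a Hilbert space, let $(\mathcal B_0,\mathcal B_1)$ be a Banach couple, and let $0<\vartheta<1$. Suppose that
\[
\|U(t)\|_{\mathfrak H\to\mathcal B_0^*}\le C,\qquad \|U(t)U(t')^*\|_{\mathcal B_1\to\mathcal B_1^*}\le C|t-t'|^{-1/\vartheta}.
\]
Then $f\mapsto U(\cdot)f$ is bounded from $\mathfrak H$ to $L^2(\R;(\mathcal B_0,\mathcal B_1)_{\vartheta,2}^*)$.

\begin{proposition}\label{p:str}
For $f\in\mathfrak H$,
\begin{equation}\label{eq:str}
\int_0^{\pi/4}\|e^{-itH}f\|_{L^q(\R^N)}^2\,dt\le C\|f\|_{\mathfrak H}^2 .
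\end{equation}
Consequently, for $f$ in the domain of $H$, $E\in\R$ and $L\ge1$,
\begin{equation}\label{eq:quasi}
\|f\|_{L^q(\R^N)}\le C\big(L^{1/2}\|f\|_{\mathfrak H}+L^{-1/2}\|(H-E)f\|_{\mathfrak H}\big).
\end{equation}
\end{proposition}

\begin{proof}
Since $dx=\beta|x|^{h-2-2\alpha}s\,ds\,d\theta$, we have
\[
\|f\|_{L^q(\R^N)}=c\,\|s^{-a_0}\tilde f\|_{L^q(X\times\R^k)},\qquad a_0=\frac{h-2+\alpha(Q-2)}{\beta Q}=1-\frac{k+2}Q .
\]
The pair $(a,\epsilon)=(a_0,2/Q)$ satisfies \eqref{eq:range}. Indeed, the first inequality is equivalent to $N<Q$. The second is equivalent to $\nu_0+k/Q>0$, which is clear for $h\ge2$ and reads $\beta k>1$ for $h=1$.

Hence \eqref{eq:range} also holds for $a=a_0/\vartheta$ and $\epsilon=2/(Q\vartheta)$, if $\vartheta<1$ is close to $1$. For these values $a+(1+k/2)\epsilon=1/\vartheta$. Apply the Keel--Tao theorem to $U(t)=\mathbf 1_{[0,\pi/4]}(t)e^{-itH}$, with $\mathcal B_0=L^2$ and $\mathcal B_1=\{f:s^af\in L^{p'}\}$. Since $\frac1q=\frac{1-\vartheta}2+\frac\vartheta p$ and $q>2$, we have by \cite[Theorems 3.7.1 and 5.5.1]{BL}
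\[
(\mathcal B_0,\mathcal B_1)_{\vartheta,2}^*=(\mathcal B_0^*,\mathcal B_1^*)_{\vartheta,2}\subset(\mathcal B_0^*,\mathcal B_1^*)_{\vartheta,q}=\{f:s^{-a_0}f\in L^q\}.
\]
This proves \eqref{eq:str}. To get \eqref{eq:quasi}, take $L^q$ norms in
\[
f=e^{-it(H-E)}f+i\int_0^te^{-it'(H-E)}(H-E)f\,dt',
\]
average over $0<t<1/(2L)$, and use the Cauchy--Schwarz inequality and \eqref{eq:str}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:window}]
If $\tau<L$ we may replace $\tau$ by $L$. So assume $1\le L\le\tau$. Put $S_0=(\tau/\beta)^{1/2}$ and $m_0=\frac{Q-2}{2\beta}+\frac12$. Fix a nonzero $\chi\in C_c^\infty(\R)$ supported in $|\xi|\le1/(2\sqrt\beta)$, and let
\[
f=S^{-m_0}\phi(S)\,w(\Theta),\qquad \phi(S)=\chi\big(\sqrt L\,(S-S_0)\big).
\]
On the support of $\phi$ we have $|S-S_0|\le S_0/2$, and $f$ lies in the domain of $H$. By \eqref{eq:polar},
\[
(H-2S_0^2)f=S^{-m_0}\Big(-\phi''+\Big(S-\frac{S_0^2}S\Big)^2\phi+\frac{\beta^{-2}(A^2-\tau^2)-\frac14}{S^2}\,\phi\Big)w .
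\]
Here $\phi''=O(L)$ and $(S-S_0^2/S)^2=O(1/L)$. Also $\|(A^2-\tau^2)w\|\le3\tau L\|w\|$ and $S^2\asymp\tau$. Since $|x|^{2\alpha}dx\,dy=c\,S^{2m_0}dS\,\psi\,d\Theta$, it follows that
\[
\|f\|_{\mathfrak H}^2\le CL^{-1/2}\|w\|^2,\qquad\|(H-2S_0^2)f\|_{\mathfrak H}^2\le CL^{3/2}\|w\|^2 .
\]
By \eqref{eq:quasi}, $\|f\|_{L^q}^2\le CL^{1/2}\|w\|^2$.

On the other hand, $dx\,dy=c\,S^{Q/\beta-1}dS\,d\Theta$ and $qm_0=Q/\beta+q/2$. Thus
\[
\|f\|_{L^q}^2\asymp\tau^{-\frac12-\frac1q}L^{-\frac1q}\|w\|_{L^q(\SA)}^2 .
\]
As $\frac12+\frac1q=1-\frac1Q$, the proof is complete.
\end{proof}

\section{Counterexamples for irrational $\alpha$}\label{s:counter}

Let $h,k\ge2$. Assume that, for some $\kappa\in(0,1]$ and $c>0$,
\begin{equation}\label{eq:dio}
|b\alpha-a|\ge c\,b^{-1/\kappa}\qquad\text{for all integers }a\text{ and }b\ge1 .
\end{equation}
Badly approximable numbers satisfy this with $\kappa=1$. Almost all numbers satisfy it for every $\kappa<1$, and by Roth's theorem so do all algebraic irrationals. Constants may now depend on $\kappa$ and $c$.

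\subsection{A chain of harmonics}

Put $\zeta_1=x_1+ix_2$ and $\zeta_2=y_1+iy_2$. Then $\zeta_1^l\zeta_2^m\in\mathcal H_{l+\beta m}$. We call $p_*=l/(l+\beta m)$ the \emph{type} of this harmonic.

Any $M$ consecutive multiples of $\beta$ meet every interval of length $CM^{-\kappa}$ modulo $1$. Indeed, Dirichlet's theorem gives coprime $a,b$ with $b\le M$ and $|b\beta-a|\le1/M$. By \eqref{eq:dio}, $b\ge(cM)^\kappa$. Finally, $b$ consecutive multiples of $\beta$ approximate a translate of $b^{-1}\mathbb Z/\mathbb Z$ within $1/b$.

Fix a small $\delta>0$. By the last paragraph, we can choose inductively normalized harmonics $\Psi^{(n)}$, $n\ge1$, of the form $c\,\zeta_1^l\zeta_2^m|_\SA$, with the following properties. Their types are alternately within $\delta$ of $1/3$ and of $2/3$. Their eigenvalues for $A$ satisfy
\begin{equation}\label{eq:steps}
C_0(\lambda^{(n)})^{-\kappa}\le\lambda^{(n+1)}-\lambda^{(n)}\le2C_0(\lambda^{(n)})^{-\kappa},
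\end{equation}
and $\lambda^{(1)}$ is as large as we wish. In particular $\lambda^{(n)}\asymp n^{1/(1+\kappa)}$. We choose the basis $\{\Psi_j\}$ so that it contains all the $\Psi^{(n)}$.

\subsection{From one harmonic to the next}

\begin{lemma}\label{l:block}
Let $\Psi,\tilde\Psi$ be consecutive members of the chain, with eigenvalues $\lambda<\tilde\lambda$. There are a compact set $\mathcal Z\subset[0,\infty)\times\{\psi\ge c\}$, with nonempty interior and measure at most $C\lambda^{1+\kappa-(N-3)/2}$, and a bounded function $F$ supported in $\mathcal Z$, such that:
\begin{itemize}
\item[(a)] $c_j(F)=-1$ if $\Psi_j=\Psi$, $c_j(F)\ne0$ if $\Psi_j=\tilde\Psi$, and $c_j(F)=0$ for all other $j$ with $\lambda_j\le\tilde\lambda$;
\item[(b)] the function $U=e^{-\lambda t}\Psi+\G F$ satisfies $U\ne0$ and $|F|\le C\lambda^{1-\kappa}|U|$ on $\mathcal Z$.
\end{itemize}
\end{lemma}

\begin{proof}
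\emph{Step 1: two tubes.} Where $\zeta_1\zeta_2\ne0$, use as coordinates on $\SA$ the arguments of $\zeta_1,\zeta_2$ and
\[
\xi=(|x|^{2\beta},x_3,\dots,x_h,y_3,\dots,y_k)\in\R^{N-3}.
\]
Put $\xi_p=(p,0,\dots,0)$. If $\Psi$ has type $p_*$ and degree $n$, then $\log|\Psi|=n\Phi(\xi)+\text{const}$, where
\[
\Phi=p_*\log|\zeta_1|+\frac{1-p_*}\beta\log|\zeta_2| .
\]
The function $\Phi$ has a unique maximum, at $\xi_{p_*}$, and this maximum is nondegenerate. Moreover
\[
2\beta\big(\Phi(\xi_{p_*})-\Phi(\xi_p)\big)=D(p_*,p):=p_*\log\frac{p_*}p+(1-p_*)\log\frac{1-p_*}{1-p}.
\]
We have $D(\frac13,\frac23)=D(\frac23,\frac13)=0.231\ldots$ and $D(\frac13,\frac12)=D(\frac23,\frac12)=0.056\ldots$.

Consider the tubes
\[
\mathcal T=\{|\xi-\xi_{p_*}|\le\lambda^{-1/2}\},\qquad\mathcal T'=\{|\xi-\xi_{1/2}|\le\lambda^{-1/2}\},
\]
whose measures are comparable to $\lambda^{-(N-3)/2}$. Put $\nu=\lambda/(2\beta)$. For small $\delta$ and large $\lambda$, Laplace's method gives
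\begin{equation}\label{eq:sizes}
\begin{aligned}
&|\Psi|^2\asymp\lambda^{\frac{N-3}2},\qquad e^{-0.24\nu}\le|\tilde\Psi|\le e^{-0.23\nu}&&\text{on }\mathcal T,\\
&e^{-0.06\nu}\le|\Psi|,\,|\tilde\Psi|\le e^{-0.05\nu}&&\text{on }\mathcal T'.
\end{aligned}
\end{equation}
The first relation also holds on the tube of twice the radius. Let $\chi_{\mathcal T}(\xi)$ and $\chi_{\mathcal T'}(\xi)$ be rescalings of a fixed nonnegative bump function, supported in $\mathcal T$ and $\mathcal T'$ respectively.

\emph{Step 2: spectral multipliers.} Let $b$ be a function with $|b|\le1$, let $\chi$ be one of the two bumps, and let $f\in\{\Psi,\tilde\Psi\}$. We claim that
\begin{align}
|b(A)(\chi f)|&\le\lambda^C\sup_{\operatorname{supp}\chi}|f|&&\text{on }\mathcal T\cup\mathcal T',\label{eq:crude}\\
|b(A)(\chi_{\mathcal T}\Psi)|&\le C|\Psi|&&\text{on }\mathcal T.\label{eq:fine}
\end{align}
For \eqref{eq:crude}, combine $\|A^{2j}b(A)(\chi f)\|\le\|A^{2j}(\chi f)\|\le\lambda^{C_j}\sup_{\operatorname{supp}\chi}|f|$ with interior elliptic estimates.

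For \eqref{eq:fine}, note that $A$ commutes with the rotations of $\zeta_1$ and $\zeta_2$. So $\phi=\Psi^{-1}b(A)(\chi_{\mathcal T}\Psi)$ depends only on $\xi$. On functions of $\xi$, consider
\[
\mathcal M=\lambda^{-1}\Psi^{-1}(A^2-\lambda^2)\Psi .
\]
This is $-\lambda^{-1}\beta^2\mathcal L_\Theta$ plus a first order term whose coefficients are linear in $\nabla\Phi$, and $\nabla\Phi(\xi_{p_*})=0$. Pass to the variable $\sqrt\lambda(\xi-\xi_{p_*})$. On the ball of radius $2$, the operator $\mathcal M$ is then uniformly elliptic, with coefficients bounded in every $C^j$ independently of $\lambda$. On that ball, $|\Psi|^2\psi\,d\Theta$ induces a measure comparable to Lebesgue measure. Since $\|\Psi\mathcal M^j\phi\|\le\|\Psi\mathcal M^j\chi_{\mathcal T}\|\le C_j$ for all $j$, interior estimates give \eqref{eq:fine}.

\emph{Step 3: the effect of a source.} An element of $\mathcal P$ that transforms like $\zeta_1^l\zeta_2^m$ under these rotations is $\zeta_1^l\zeta_2^m$ times a sum of terms of degree $0$ or at least $1$. Hence
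\[
\chi\Psi=\gamma\Psi+w,\qquad\gamma=\int\chi|\Psi|^2\psi\,d\Theta,
\]
where $w$ involves only eigenvalues $\ge\lambda+1$. Consider a source $2\lambda e^{-\lambda t}\varphi(t)\chi\Psi\psi$, with $\varphi$ bounded and compactly supported. By \eqref{eq:green}, $e^{\lambda t}$ times its image under $\G$ equals
\begin{equation}\label{eq:source}
\gamma\,\Psi\int\min\{1,e^{2\lambda(t-t')}\}\,\varphi(t')\,dt'+\int b_{t-t'}(A)(\chi\Psi)\,\varphi(t')\,dt' .
\end{equation}
Here $b_t$ is supported in $[\lambda+1,\infty)$, with $|b_t|\le e^{-t}$ for $t\ge0$ and $|b_t|\le e^{2\lambda t}$ for $t<0$. We call the second term the remainder. The same formula holds for $\tilde\Psi$ and $\tilde\lambda$.

\emph{Step 4: the construction.} Let $\gamma_1,\gamma_2,\gamma_3$ be the values of $\gamma$ for $\chi_{\mathcal T}\tilde\Psi$, $\chi_{\mathcal T}\Psi$ and $\chi_{\mathcal T'}\Psi$. By \eqref{eq:sizes},
\[
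e^{-\nu}\le\gamma_1\le1,\qquad\gamma_2\asymp1,\qquad\gamma_3\ge\lambda^{-C}e^{-0.12\nu}.
\]
Put $d=\tilde\lambda-\lambda$ and $\mu=2d$, and define $T$ by $\gamma_1e^{dT}=e^{0.2\nu}$. Then $T\asymp\lambda^{1+\kappa}$. Let $F=F^1+F^2+F^3$, where
\begin{align*}
F^1&=2\tilde\lambda e^{-\tilde\lambda t}\,\mathbf 1_{[0,1]}(t)\,\chi_{\mathcal T}\tilde\Psi\psi,\\
F^2&=-2\lambda e^{-\lambda t}\,\gamma_2^{-1}\mu e^{-\mu t}\,\mathbf 1_{[0,T]}(t)\,\chi_{\mathcal T}\Psi\psi,\\
F^3&=-2\lambda e^{-\lambda t}\,\gamma_3^{-1}e^{-\mu T}\,\mathbf 1_{[T+1,T+2]}(t)\,\chi_{\mathcal T'}\Psi\psi .
\end{align*}
Thus $F^1$ creates a small multiple of $\tilde\Psi$, $F^2$ slowly damps $\Psi$, and $F^3$ removes what is left of $\Psi$. Put
\[
\mathcal Z=([0,T]\times\mathcal T)\cup([T+1,T+2]\times\mathcal T').
\]
The coefficient of $\Psi$ in (a) is $-(1-e^{-\mu T})-e^{-\mu T}=-1$, and that of $\tilde\Psi$ is $\gamma_1$. The other coefficients vanish because $\tilde\lambda<\lambda+1$. This proves (a).

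We now estimate $e^{\lambda t}U$ using \eqref{eq:sizes}--\eqref{eq:source}. On $[0,T]\times\mathcal T$, the $\Psi$-term is $e^{-\mu t}(1+o(1))\Psi$ as $\lambda\to\infty$. The $\tilde\Psi$-term is at most
\[
\gamma_1e^{-dt}e^{-0.23\nu}\le e^{-\mu t}e^{-0.03\nu}.
\]
The remainders of $F^1,F^2,F^3$ are at most
\[
\lambda^Ce^{-0.23\nu}e^{-t},\qquad C\mu e^{-\mu t}|\Psi|,\qquad\lambda^Ce^{0.07\nu}e^{-2\lambda}e^{-\mu T},
\]
respectively. Hence $e^{\lambda t}|U|\ge\frac12e^{-\mu t}|\Psi|$, while $e^{\lambda t}|F|\le C\lambda\mu e^{-\mu t}|\Psi|$.

On $[T+1,T+2]\times\mathcal T'$, the $\tilde\Psi$-term has modulus at least $\frac12e^{0.14\nu}e^{-\mu T}$. All the other terms, and $e^{\lambda t}|F|$, are at most $\lambda^Ce^{0.07\nu}e^{-\mu T}$. Since $\lambda\mu\asymp\lambda^{1-\kappa}$, this proves (b).
\end{proof}

\subsection{Proof of Theorem \ref{t:counter}}

Let $F^{(n)},U^{(n)},\mathcal Z^{(n)}$ be given by Lemma \ref{l:block} for the pair $\Psi^{(n)},\Psi^{(n+1)}$. We construct bounded, compactly supported sources $G_n$, starting from $G_1=0$, such that
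\[
v^{(n)}=e^{-\lambda^{(1)}t}\Psi^{(1)}+\G G_n
\]
has the following property. In its expansion $\sum_jb_je^{-\lambda_jt}\Psi_j$, valid for large $t$, the only nonzero coefficient with $\lambda_j\le\lambda^{(n)}$ is the coefficient $b$ of $\Psi^{(n)}$.

Suppose that $G_n$ is given. The functions $e^{\lambda_jt}\Psi_j$ are linearly independent and real analytic on the connected set $\R\times(\SA\setminus\Sigma)$. So there are smooth $\phi_j$, supported in $\mathcal Z^{(n)}$, with $c_{j'}(\phi_j)=\delta_{jj'}$ whenever $\lambda_j,\lambda_{j'}\le\lambda^{(n+1)}$. For large $T_n$, put
\[
G_{n+1}=G_n+be^{-\lambda^{(n)}T_n}F^{(n)}(\cdot-T_n)-\sum_{\lambda^{(n)}<\lambda_j\le\lambda^{(n+1)}}b_je^{-\lambda_jT_n}\phi_j(\cdot-T_n).
\]
By (a), $v^{(n+1)}$ has the required property.

Let $T_n\to\infty$. By interior elliptic estimates, uniformly on $\mathcal Z^{(n)}$,
\[
b^{-1}e^{\lambda^{(n)}T_n}v^{(n+1)}(\cdot+T_n)\to U^{(n)},\qquad b^{-1}e^{\lambda^{(n)}T_n}G_{n+1}(\cdot+T_n)\to F^{(n)} .
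\]
Also $v^{(n+1)}-v^{(n)}\to0$ uniformly on compact sets disjoint from $\R\times\Sigma$. Let $\mathcal Z_n$ be the translate of $\mathcal Z^{(n)}$ by $T_n$. By (b), we can fix $T_n\ge n$ so large that:
\begin{itemize}
\item $\mathcal Z_n$ lies beyond $\mathcal Z_1,\dots,\mathcal Z_{n-1}$;
\item $v^{(n+1)}\ne0$ and $|G_{n+1}|\le C(\lambda^{(n)})^{1-\kappa}|v^{(n+1)}|$ on $\mathcal Z_n$;
\item $|v^{(n+1)}-v^{(n)}|\le2^{-n}|v^{(i+1)}|$ on $\mathcal Z_i$, for every $i<n$;
\item $\|e^{(\lambda^{(n)}-1)t}(G_{n+1}-G_n)\|_{L^{q'}}\le2^{-n}$.
\end{itemize}

Then $G=\lim G_n$ satisfies $e^{\tau t}G\in L^{q'}$ for every $\tau$. Put $v=e^{-\lambda^{(1)}t}\Psi^{(1)}+\G G$. We have $|v|\ge\frac12|v^{(n+1)}|>0$ on $\mathcal Z_n$. Define $W=G/v$ on $\bigcup_n\mathcal Z_n$ and $W=0$ elsewhere. The function $u=\rho^{-(Q-2)/2}v$ is the sum of a Grushin harmonic and a function of finite energy. It is a nontrivial weak solution of \eqref{eq:u} in $\R^N$, with $V=\rho^{-2}W$.

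By construction, $c_j(G)=\lim_nc_j(G_n)$ equals $-1$ for $\Psi_j=\Psi^{(1)}$ and $0$ otherwise. So Proposition \ref{p:carleman} gives $e^{\tau t}v\in L^q$ for all large $\tau\notin\operatorname{spec}A$. Thus $u$ vanishes to infinite order at $0$.

On $\mathcal Z_n$ we have $|W|\le C(\lambda^{(n)})^{1-\kappa}$ and $\psi\ge c$. For $\kappa=1$ this proves (ii). In general,
\[
\int_{\R^N}|V|^{Q/2}\le C\sum_n(\lambda^{(n)})^{(1-\kappa)\frac Q2+1+\kappa-\frac{N-3}2}.
\]
Since $\lambda^{(n)}\asymp n^{1/(1+\kappa)}$, the series converges if $(1-\kappa)\frac Q2+2(1+\kappa)<\frac{N-3}2$. This holds when $N\ge12$ and $\kappa$ is close to $1$, which proves (i). \qed

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{l:kernel}]
For $\nu\ge-\frac12$ we have $|J_\nu(M)|\le(M/2)^\nu/\Gamma(\nu+1)$, and $Z_l$ grows at most polynomially in $l$. This gives the bound for $M\le2$. Now let $M\ge1$. If $h=1$ there are only two terms, and each is $O(M^{-1/2})$. If $h\ge2$ the term $l=0$ is bounded, so it remains to treat $l\ge1$.

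For $\nu>0$, Schl\"afli's formula \cite[\S6.22]{W} reads
\[
e^{-i\pi\nu/2}J_\nu(M)=\frac1{2\pi i}\int_{\infty-i\pi}^{\infty+i\pi}e^{-iM\cosh w-\nu w}\,dw .
\]
We take as contour $\Gamma$ the arc
\[
w=\frac1{\sqrt M+M|\phi|}+i\phi,\qquad|\phi|\le\pi,
\]
together with the horizontal rays joining its endpoints to $\infty\pm i\pi$. The real part of the arc is a $1$-Lipschitz function of $\phi$. On $\Gamma$ we have
\[
|e^{-iM\cosh w}|\le e^2,\qquad\operatorname{Re}w\ge c/M,\qquad|w|\operatorname{Re}w\ge c/M .
\]
It therefore suffices to bound $\int_\Gamma|\Xi(w)|\,|dw|$, where $\Xi(w)=\sum_{l\ge1}e^{-\nu_lw}Z_l(\theta,\theta')$.

For $\operatorname{Re}w\ge1$ we have $|\Xi|\le Ce^{-\nu_1\operatorname{Re}w}$, which contributes $O(1)$. For $\operatorname{Re}w\le1$, let $\gamma\in[0,\pi]$ be the angle between $\theta$ and $\theta'$. The formula for the Poisson kernel of the ball gives
\[
|\Xi(w)|\le C+\frac{C\,|\sinh(w/\beta)|}{|\cosh(w/\beta)-\cos\gamma|^{h/2}} .
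\]
We factor
\[
\cosh\frac w\beta-\cos\gamma=2\sinh\frac{w+i\beta\gamma}{2\beta}\,\sinh\frac{w-i\beta\gamma}{2\beta}.
\]
Both arguments have imaginary part at most $\frac\pi2(1+\frac1\beta)<\pi$ in absolute value. So the modulus of this product is comparable to $|w+i\beta\gamma|\,|w-i\beta\gamma|$.

By symmetry we may assume $\operatorname{Im}w\ge0$. Then $|w+i\beta\gamma|\ge|w|$ and $|w-i\beta\gamma|\ge\operatorname{Re}w$, so
\[
|\Xi(w)|\le C+\frac{C\,(|w|\operatorname{Re}w)^{-\frac{h-2}2}}{|w-i\beta\gamma|}\le C+\frac{CM^{\frac{h-2}2}}{|w-i\beta\gamma|}.
\]
Since $\operatorname{Re}w\ge c/M$, the integral of $|w-i\beta\gamma|^{-1}$ over $\Gamma\cap\{\operatorname{Re}w\le1\}$ is at most $C\log(2+M)$. The lemma follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFL} L. Abatangelo, A. Ferrero, P. Luzzini, \emph{On solutions to a class of degenerate equations with the Grushin operator}, J. Differential Equations 445 (2025), 113666; arXiv:2410.12637.

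\bibitem{BG} A. Banerjee, N. Garofalo, \emph{A strong unique continuation result for the Baouendi operator}, arXiv:2602.09322.

\bibitem{BMal} A. Banerjee, A. Mallick, \emph{On the strong unique continuation property of a degenerate elliptic operator with Hardy type potential}, arXiv:1807.01947.

\bibitem{BMan} A. Banerjee, R. Manna, \emph{Carleman estimates for a class of variable coefficient degenerate elliptic operators with applications to unique continuation}, arXiv:2011.12624.

\bibitem{BL} J. Bergh, J. L\"ofstr\"om, \emph{Interpolation Spaces}, Springer, 1976.

\bibitem{BrL} R. Bramati, P. Luzzini, \emph{Grushin spherical harmonics in non-degenerate dimension one}, arXiv:2610.31137.

\bibitem{DL} H. De Bie, P. Lian, \emph{Carleman estimates for higher step Grushin operators}, arXiv:2402.07348.

\bibitem{dFG} D. G. de Figueiredo, J.-P. Gossez, \emph{Strict monotonicity of eigenvalues and unique continuation}, Comm. Partial Differential Equations 17 (1992).

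\bibitem{EV} L. Escauriaza, L. Vega, \emph{Carleman inequalities and the heat operator II}, Indiana Univ. Math. J. 50 (2001), 1149--1169.

\bibitem{FGW} B. Franchi, C. E. Guti\'errez, R. L. Wheeden, \emph{Weighted Sobolev--Poincar\'e inequalities for Grushin type operators}, Comm. Partial Differential Equations 19 (1994).

\bibitem{G} N. Garofalo, \emph{Unique continuation for a class of elliptic operators which degenerate on a manifold of arbitrary codimension}, J. Differential Equations 104 (1993), 117--146.

\bibitem{GS} N. Garofalo, Z. Shen, \emph{Carleman estimates for a subelliptic operator and unique continuation}, Ann. Inst. Fourier 44 (1994), 129--166.

\bibitem{J} D. Jerison, \emph{Carleman inequalities for the Dirac and Laplace operators and unique continuation}, Adv. Math. 62 (1986).

\bibitem{JK} D. Jerison, C. E. Kenig, \emph{Unique continuation and absence of positive eigenvalues for Schr\"odinger operators}, Ann. of Math. 121 (1985).

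\bibitem{JZ} Q. Jia, J. Zhang, \emph{Pointwise dispersive estimates for Schr\"odinger and wave equations in a conical singular space}, arXiv:2411.16029.

\bibitem{KeT} M. Keel, T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998), 955--980.

\bibitem{KT1} H. Koch, D. Tataru, \emph{Carleman estimates and unique continuation for second-order elliptic equations with nonsmooth coefficients}, Comm. Pure Appl. Math. 54 (2001).

\bibitem{KT2} H. Koch, D. Tataru, \emph{$L^p$ eigenfunction bounds for the Hermite operator}, Duke Math. J. 128 (2005).

\bibitem{Me} V. Z. Meshkov, \emph{On the possible rate of decay at infinity of solutions of second order partial differential equations}, Math. USSR-Sb. 72 (1992).

\bibitem{Mo} R. Monti, \emph{Sobolev inequalities for weighted gradients}, Comm. Partial Differential Equations 31 (2006).

\bibitem{Pa} Y. Pan, \emph{Unique continuation for Schr\"odinger operators with singular potentials}, Comm. Partial Differential Equations 17 (1992).

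\bibitem{So} C. D. Sogge, \emph{Strong uniqueness theorems for second order elliptic differential equations}, Amer. J. Math. 112 (1990).

\bibitem{Sz} G. Szeg\H{o}, \emph{Orthogonal Polynomials}, 4th ed., Amer. Math. Soc., 1975.

\bibitem{Ta} K. Taira, \emph{Dispersive estimates and optimality for Schr\"odinger equations on product cones}, arXiv:2503.21527.

\bibitem{W} G. N. Watson, \emph{A Treatise on the Theory of Bessel Functions}, 2nd ed., Cambridge Univ. Press, 1944.

\end{thebibliography}

\end{document}
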